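# A weak Mordell–Weil theorem for zero-cycles on a product of elliptic curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E$ and $E'$ be elliptic curves over $\mathbb Q$ that have no complex multiplication and are not isogenous over $\overline{\mathbb Q}$. We prove that $CH_0(E\times E')/p^n$ is finite for every prime $p$ at which both curves have good ordinary reduction, and that the Albanese kernel has finite $p$-adic completion. For odd $p$ the same holds for the associated Kummer surface. Nothing is assumed about ranks or Tate–Shafarevich groups. The proof exhibits arbitrary points over totally real fields as leading terms of families of Heegner points, and shows that zero-cycles made from Heegner points are invisible to $p$-adic functionals.

## 1. Introduction

Let $X$ be a smooth projective surface over a number field and $CH_0(X)$ its Chow group of zero-cycles. The Albanese kernel $T(X)$ consists of the classes of degree zero with trivial image in the Albanese variety. By the Mordell–Weil theorem, $CH_0(X)/T(X)$ is finitely generated. Conjectures of Bass, Beilinson and Bloch predict that $CH_0(X)$ is itself finitely generated and that $T(X)$ is finite. They predict in particular a weak Mordell–Weil theorem:
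$$
\#\,CH_0(X)/n\ \overset{?}{<}\ \infty .
$$

For surfaces with $p_g=0$ that are not of general type, finite generation is due to Colliot-Thélène–Raskind and Salberger (see [CR]). When $p_g>0$, the known results concern subgroups of $T(X)$. Mildenhall [Mi] and Langer–Saito [LS] proved finiteness theorems for the torsion when $X$ is the square of an elliptic curve. Gazaki and Love [GL] found many products of curves for which the subgroup of $T(X)$ coming from rational points is finite. They were preceded by examples of Prasanna and Srinivas that use Heegner points. But $T(X)$ is generated by closed points of unbounded degree. To our knowledge, $CH_0(X)/n$ was not known to be finite for any surface with $p_g>0$ over a number field and any $n>1$.

Throughout, $E$ and $E'$ are elliptic curves over $\mathbb Q$ without complex multiplication and not isogenous over $\overline{\mathbb Q}$. We put $X=E\times E'$, and $p$ is a prime of good ordinary reduction for both curves. Such primes have density one.

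**Theorem A.** *The groups $T(X)/p^n$ are finite, of order bounded independently of $n$. Hence $CH_0(X)/p^n$ is finite, and $\varprojlim CH_0(X)/p^n$ is a finitely generated $\mathbb Z_p$-module of rank*
$$
1+\operatorname{rank}E(\mathbb Q)+\operatorname{rank}E'(\mathbb Q).
$$

This is the rank predicted by Beilinson and Bloch. So for these surfaces, finite generation of $CH_0(X)$ would imply finiteness of $T(X)$. There is also a version for K3 surfaces.

**Theorem A′.** *Let $Y$ be the Kummer surface of $X$ and $A_0(Y)$ its group of zero-cycle classes of degree zero. If $p$ is odd, the groups $A_0(Y)/p^n$ are finite of bounded order.*

Both follow from a theorem about an integral model. Let $N$ be the product of $p$ and the two conductors, and let $\mathcal X$ be the abelian scheme over $\mathbb Z[1/N]$ extending $X$. Let $e,e'$ be the projections of $\mathcal X$ onto its two axes, and put
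$$
\mathrm{pr}=(1-e_*)(1-e'_*),\qquad C=\mathrm{pr}\,CH^2(\mathcal X).
$$
Restriction to the generic fibre maps $C$ onto $T(X)$.

**Theorem B.** $\operatorname{Hom}(C,\mathbb Z_p)=0$.

Theorem B says that $C$ is $p$-divisible modulo torsion. The $p$-torsion of $CH^2(\mathcal X)$ is known to be finite, and Theorem A follows (Section 3).

We outline the proof of Theorem B. A homomorphism $C\to\mathbb Z_p$ gives a Galois-invariant pairing $\beta:E(\overline{\mathbb Q})\times E'(\overline{\mathbb Q})\to\mathbb Q_p$ such that $[L:\mathbb Q]\beta$ is integral on $L$-points. By a moving lemma it suffices to prove that $\beta(P,Q)=0$ for points over a totally real field $F$ of odd degree. Over such a field one Shimura curve parametrizes both $E$ and $E'$.

We first show that $\beta$ vanishes on pairs of Heegner points. Its values there are the coefficients of a generating series of the kind introduced by Kudla [Ku]. The methods of W. Zhang [Zh] and Bruinier–Raum [BR] show that this series is a Hilbert–Siegel cusp form. If it were non-zero, it would be a theta lift from a quadratic space that does not exist. (For a related use of representation theory to kill cycles on products of Shimura curves, see [QZ].)

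The points $P$ and $Q$ need not be Heegner points. However, we find a CM field $K$, non-zero constants $b,b'$, and for every $n$ a cyclic extension $L/K$ of degree $p^n$, such that
$$
p^{-n}bP+(\text{Heegner points})\in E(L)\otimes\mathbb Z_p,\qquad p^{-n}b'Q+(\text{Heegner points})\in E'(L)\otimes\mathbb Z_p .
$$
Pairing these gives the denominator $p^{2n}$, whereas only $p^n$ is allowed. So $\beta(P,Q)=0$. The construction combines the non-vanishing theorem of Cornut and Vatsal [CV] with Kolyvagin's method [Ko], as Çiperiani and Wiles did for another purpose in [CW]. It uses higher derivatives of Heegner points, as in [Da], and Sweeting's ultraprimes [Sw].

We do not treat supersingular or bad primes, and we do not prove that $T(X)$ is torsion. Remark 2.8.1 locates the hypotheses in the argument.

## 2. The proof of Theorem B

Fix a homomorphism $\alpha:C\to\mathbb Z_p$, and embeddings of $\overline{\mathbb Q}$ and $\overline{\mathbb Q}_p$ in $\mathbb C$. Let $\iota$ be complex conjugation. A hat denotes finite adeles, and $\mathrm{Nm}$ is the absolute norm.

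### 2.1. The pairing $\beta$

Points $P\in E(L)$ and $Q\in E'(L)$ over a number field define a map $\operatorname{Spec}\mathcal O_L[1/N]\to\mathcal X$. Let $\{P,Q\}_L\in C$ be the projection of the resulting cycle. It is the push-forward of the product of the divisors $(P)-(0)$ and $(Q)-(0)$. As class groups are finite, it is bilinear modulo torsion. Thus
$$
\beta(P,Q)=[L:\mathbb Q]^{-1}\alpha(\{P,Q\}_L)
$$
is bilinear, Galois-invariant and independent of $L$. We extend it $\mathbb Q_p$-bilinearly. By construction,
$$
[L:\mathbb Q]\,\beta\bigl(E(L)\otimes\mathbb Z_p,\ E'(L)\otimes\mathbb Z_p\bigr)\subset\mathbb Z_p.\tag{int}
$$

**Lemma 2.1.1.** *If $\beta(E(F),E'(F))=0$ for every totally real field $F$ of odd degree at least $3$, then $\alpha=0$.*

*Proof.* Let $Z\subset\mathcal X$ be integral of codimension two. Take a hypersurface section of large degree that contains $Z$ and the zero section and has smooth generic fibre. If $Z$ is vertical, require that the section not contain the whole fibre through $Z$. Resolving its horizontal component gives a regular projective arithmetic surface $\mathcal Y\to\mathcal X$ with a prime divisor mapping onto $Z$. The generic fibre of $\mathcal Y$ is geometrically connected and has a rational point. It suffices to show that $\alpha\circ\mathrm{pr}$ kills $\operatorname{Pic}(\mathcal Y)$. This group is spanned over $\mathbb Q$ by ample classes $\mathcal L$ of odd generic degree.

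Let $n$ be large and odd. On a real curve with a real point, every divisor class of large degree contains a sum of real points [Sc, Thm. 2.7]. These points can be taken distinct. Indeed, reserve $g$ distinct real points forming a non-special divisor, where $g$ is the genus, perturb the other points, and compensate by moving the reserved ones. So the sections of $\mathcal L^n$ with distinct real zeros form a non-empty real open set.

At each of the finitely many primes $\ell$ with non-integral fibre, the sections that vanish on no component of the fibre form a non-empty $\ell$-adic open set. Hilbert's irreducibility theorem with weak approximation gives a section in all these sets whose generic divisor is a single closed point. The residue field of this point is totally real of odd degree. The divisor of the section is the closure of the point plus whole fibres, and whole fibres are principal. Hence $\mathcal L^n$ is killed. ∎

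### 2.2. Shimura curves

Fix a totally real field $F\subset\overline{\mathbb Q}$ of odd degree $d\ge3$. Let $B/F$ be the quaternion algebra ramified exactly at the $d-1$ real places other than the given one, and let $G=B^\times/F^\times$. For $U\subset G(\hat F)$ compact open, the Shimura curve $M_U/F$ is projective, and
$$
M_U(\mathbb C)=G(F)\backslash(\mathbb C-\mathbb R)\times G(\hat F)/U .
$$

Both $E$ and $E'$ are modular over $F$, since newforms admit base change to every totally real field [Di, Thm. 1.2]. Let $\pi$ be the direct limit over $U$, tensored with $\mathbb Q$, of the groups of morphisms $M_U\to E_F$ that send the Hodge classes to torsion points. It is an irreducible self-dual representation of $G(\hat F)$, namely the finite part of the automorphic representation attached to $E_F$ [YZZ2, §1.2]. Define $\pi'$ similarly. Then $\pi\not\cong\pi'$.

For $f\in\pi^U$ and $f'\in\pi'^U$ put $\beta_{f,f'}(x)=\beta(f(x),f'(x))$, and extend this linearly to divisors on $M_U$ over $\overline{\mathbb Q}$.

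**Lemma 2.2.1.** *The functional $\beta_{f,f'}$ kills principal divisors and the class of the Hodge bundle $\omega_U$.*

*Proof.* Choose non-constant $f_0,f_0'$ of a small level $U_0$ that is maximal outside $N$. By bilinearity and irreducibility we may assume that $f=gf_0$ and $f'=g'f_0'$. The curve $M_{U_0}$ has a smooth proper model $\mathcal M$ over $\mathcal O_F[1/N]$, to which $f_0$ and $f_0'$ extend.

Take a rational function on a geometric component of $M_U$. Form its divisor on a normal proper model that maps to $\mathcal M\times\mathcal M$ by $(g,g')$, and push forward to $\mathcal X$. We must show that $\alpha\circ\mathrm{pr}$ kills the vertical part. Over a finite field, a curve in $E\times E'$ has torsion image under $\mathrm{pr}$ if it induces the zero homomorphism $E\to E'$. We check that this holds for each vertical component.

Let $v\nmid N$. By the congruence relation [Ca], [Ne, §1], the special fibre of the Hecke correspondence at $v$ is supported on the graph of the Frobenius $\mathrm{Fr}$ and its transpose. A vertical component over $v$ therefore maps either to a point or to a curve $(\mathrm{Fr}^a\times\mathrm{Fr}^b)(\Gamma)$, where $\Gamma$ is a geometric component of the reduction of a Hecke correspondence prime to $v$. That correspondence is smooth and proper at $v$, so $\Gamma$ lifts to characteristic zero. Its image under $f_0\times f_0'$ thus induces the reduction of an element of $\operatorname{Hom}_{\overline{\mathbb Q}}(E,E')=0$. Since $f_0$ and $f_0'$ commute with $\mathrm{Fr}$, the first claim follows.

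Finally, $(f,f')\mapsto\beta_{f,f'}(\omega_U)/\deg\omega_U$ is independent of $U$. It is an invariant pairing on $\pi\times\pi'$, so it is zero. ∎

### 2.3. Formal Hilbert–Siegel cusp forms

Write $Z=\left(\begin{smallmatrix}\tau&z\\z&\tau'\end{smallmatrix}\right)$ for a point of the Siegel space $\mathfrak H_2^d$. Write $A=\left(\begin{smallmatrix}n&r\\r&m\end{smallmatrix}\right)$ for a totally positive definite matrix over $F$, and put $D=n-r^2/m$. Let $\mathbf e(x)=\exp(2\pi i\sum_{v\mid\infty}x_v)$. Let $\mathsf P\subset\mathrm{Sp}_4$ be the Siegel parabolic, and embed $\mathrm{SL}_2$ in $\mathrm{Sp}_4$ so that it acts in the usual way on $\tau$.

Fix a principal congruence subgroup $\mathcal K\subset\mathrm{Sp}_4(\hat{\mathcal O}_F)$. Let $\mathcal F_k$ be the space of families of formal series
$$
\Phi_g=\sum_Ac(g,A)\,\mathbf e(\operatorname{tr}AZ)=\sum_m\phi_{g,m}(\tau,z)\,\mathbf e(m\tau'),\qquad g\in\mathrm{Sp}_4(\hat F)/\mathcal K,
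$$
such that:

- (a) $\Phi_{\gamma g}|_k\gamma=\Phi_g$ for $\gamma\in\mathsf P(F)$;
- (b) each $\phi_{g,m}$ converges absolutely and locally uniformly, and the same identity holds for $\gamma\in\mathrm{SL}_2(F)$.

For $F=\mathbb Q$ the next result is due to Bruinier and Raum [BR], whose strategy we follow. See [Po] and [Rau] for other theorems of this kind.

**Proposition 2.3.1.** *Every $\Phi\in\mathcal F_k$, $k\geq 1$, is the Fourier expansion of a holomorphic cusp form.*

*Proof. Step 1: $\dim\mathcal F_k\ll k^{3d}$.* Implied constants depend only on $F$ and $\mathcal K$. Let $\mathsf B\subset\mathsf P$ be the Borel subgroup with lower triangular image in $\mathrm{GL}_2$. If $g$ has diagonal part $(a_1,a_2,a_1^{-1},a_2^{-1})$ in the corresponding Iwasawa decomposition, put
$$
h_1(g,A)=\mathrm{Nm}(D)|a_1|^{-2},\qquad h_2(g,A)=\mathrm{Nm}(m)|a_2|^{-2}.
$$
By (a), $\mathsf P(F)$ permutes the support $\{(g,A):c(g,A)\ne0\}$. It preserves $h_1h_2$, and $\mathsf B(F)$ preserves both factors. On the support, $h_2$ has bounded denominators. By Hermite's inequality for binary lattices over $\mathcal O_F$, every orbit contains a pair with $h_2\ll(h_1h_2)^{1/2}$.

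Suppose $\Phi\neq0$. Choose a pair in the support with minimal $h_2=\mu$, and let $g_0$ and $m$ be its group element and lower right entry. Let $J$ be the Jacobi group. Every term of $\phi_{g,m}$ with $g\in J(\hat F)g_0$ has $h_2=\mu$, and hence $h_1\gg\mu$.

For $u,v\in\mathbb R^d$ and $y=\operatorname{Im}\tau$, the $J(F)$-invariant norm of $\phi_{g,m}(\tau,u\tau+v)$ is
$$
\mathrm{Nm}(y)^{k/2}\,\Bigl|\sum_{n,r}c(g,A)\,\mathbf e\bigl((D+m(u+r/m)^2)\tau+2rv\bigr)\Bigr|.
$$
Since $h_1$ is bounded below, this decays on a Siegel set. So it attains a positive maximum, at a point $(g,\tau,u,v)$ with $\mathrm{Nm}(y)|a_1|^2\gg1$.

Replace $\tau$ by $\tau+sy$. The sum becomes a series $\psi(s)=\sum b_\nu e^{2\pi i\nu s}$ on $\operatorname{Im}s>-1$. Let $\nu_0$ be the least exponent coming from the support. The maximum principle for the bounded function $\psi(s)e^{-2\pi i\nu_0s}$ on $\operatorname{Im}s\ge-\epsilon$ gives
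$$
|\psi(0)|\le|\psi(0)|\,(1-\epsilon)^{-dk/2}e^{-2\pi\nu_0\epsilon}.
$$
Hence $4\pi\nu_0\le dk$. The corresponding term has $\nu_0\ge d\,\mathrm{Nm}(Dy)^{1/d}$, so it satisfies $h_2\ll h_1\ll k^d$.

Using $\mathsf B(F)$, move this pair so that $g$ lies in a fixed compact set, $r/m$ is bounded, and all conjugates of $m$ and $D$ are $O(k)$. There are $O(k^{3d})$ such pairs, which proves the bound.

*Step 2: an algebraic relation.* For suitable $k_0$ and weights $l$ divisible by $k_0$, the holomorphic forms of level $\mathcal K$ have dimension $\gg l^{3d}$. Their products with positive powers of $\Phi$ lie in the spaces $\mathcal F$. Step 1 therefore gives a non-trivial polynomial relation for $\Phi$ with holomorphic modular coefficients. If $\Xi$ is its leading coefficient, then $\Xi\Phi$ satisfies a monic relation. By strong approximation no $\Xi_g$ is zero.

*Step 3: convergence.* Consider the restriction of $\Phi_g$ to $z=0$. By (b), its coefficients in $\tau'$ are Hilbert modular forms in $\tau$ of weight $k$ and fixed level. By (a), the same holds with $\tau$ and $\tau'$ exchanged. The restriction therefore lies in the tensor product of two finite-dimensional spaces of modular forms, and so converges. Applying (a) again, for $z\in F\tau+F$ the series $\sum_m\phi_{g,m}(\tau,z)\mathbf e(m\tau')$ converges absolutely on the whole fibre of $\mathfrak H_2^d$ over $(\tau,z)$. Call these the torsion fibres. They are dense.

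The monic relation bounds $\Xi_g\Phi_g$ on torsion fibres, locally uniformly in $\mathfrak H_2^d$. Fourier inversion in $\operatorname{Re}\tau'$ then bounds its Fourier–Jacobi coefficients there, and by density everywhere. Hence $\Xi_g\Phi_g$ converges.

Its quotient by $\Xi_g$ is meromorphic, and agrees with $\Phi_g$ on each torsion fibre where $\Xi_g\not\equiv0$. A polar component that is not a union of fibres would meet such a fibre transversally at a general point, which is impossible. If $\Xi_g$ vanishes to some order along a union of fibres, then so do all its Fourier–Jacobi coefficients, and hence so do those of $\Xi_g\Phi_g$. Thus there are no poles.

So $\Phi_g$ converges. The groups $\mathsf P(F)$ and $\mathrm{SL}_2(F)$ generate $\mathrm{Sp}_4(F)$, so $\Phi$ is modular. It is cuspidal because only definite $A$ occur. ∎

### 2.4. The vanishing of $\beta$ on CM points

**Proposition 2.4.1.** *For all $f\in\pi$ and $f'\in\pi'$, the function $\beta_{f,f'}$ vanishes at every CM point.*

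*Proof.* Regard $B$ as a quadratic space under the reduced norm. Its special orthogonal group is
$$
H=\{(h_1,h_2):\mathrm{Nrd}\,h_1=\mathrm{Nrd}\,h_2\}/F^\times,
$$
acting by $x\mapsto h_1xh_2^{-1}$. Let $x=(x_1,x_2)\in B^2$ have totally positive definite Gram matrix $A$. Then $x_2^{-1}x_1$ generates a CM field and has two fixed points $w\in\mathbb C-\mathbb R$. For a Schwartz function $\varphi$ on $\hat B^2$ put
$$
\mathbf b(x,h)=\sum_w\beta\bigl(f[x_2w,h_1],\,f'[w,h_2]\bigr),\qquad
c(A,\varphi)=\int_{H_x(F)\backslash H(\hat F)}\varphi(h^{-1}x)\,\mathbf b(x,h)\,dh .
$$
The integral is a finite sum, and by Witt's theorem it does not depend on $x$. Let $\Theta(\varphi)=\sum_Ac(A,\varphi)\mathbf e(\operatorname{tr}AZ)$.

The two terms of $\mathbf b$ are exchanged by complex conjugation, so they are equal. By Shimura reciprocity, $\mathbf b(x,\cdot)$ is left invariant under $H_x(\hat F)$. Take $x_2=1$ and let $\varphi$ have small support around a point of the closed orbit $H(\hat F)x$. Then $c(A,\varphi)$ is a non-zero multiple of the value of $\beta_{f,f'}$ at any prescribed CM point. So it suffices to prove that $\Theta=0$.

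Let $\omega$ be the Weil representation of $\mathrm{Sp}_4(\hat F)$. We claim that the family $\Theta(\omega(g)\varphi)$ belongs to $\mathcal F_2$ for some $\mathcal K$. Condition (a) is immediate from the formulas for the action of $\mathsf P$.

For (b), fix $\xi\in B$ of norm $m$. Its stabilizer is $H_\xi=\{(\xi g\xi^{-1},g)\}\cong G$. Take $x_2=\xi$ and $x_1=\xi(r/m+y)$ with $y$ of trace zero, so that $D=m\,\mathrm{Nrd}\,y$. Integrate first over $H_\xi(\hat F)$; the remaining integral is a finite sum. Write the Schwartz function of $x_1$ as a sum of products of a function of $r$ and a function of $y$. The $m$th Fourier–Jacobi coefficient then becomes a finite sum of products of a Jacobi theta series for the line $F\xi$ with a series
$$
\sum_y\mathbf e(m\,\mathrm{Nrd}(y)\,\tau)\int_{G_y(F)\backslash G(\hat F)}\varphi_0(g^{-1}yg)\,\beta_{f_1,f_1'}\bigl([w_y,g]+[\bar w_y,g]\bigr)\,dg .
$$
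Here $y$ runs over the conjugacy classes of trace zero and totally positive norm, $w_y$ is a fixed point of $y$, and $f_1,f_1'$ are translates of $f,f'$.

By Lemma 2.2.1, this series is a linear functional on the Picard group applied to Kudla's generating series of CM divisors, whose constant term is a multiple of the Hodge class. The Gross–Kohnen–Zagier theorem over $F$ [YZZ1] says that this generating series converges and transforms with weight $3/2$ under the Weil representation of the trace zero space. The tensor product of that representation with the Weil representation of $F\xi$ is the action of $\mathrm{SL}_2$ through $\omega$. This gives (b).

Suppose $\Theta\neq0$. Apply Proposition 2.3.1 and project to an irreducible summand. We obtain a cuspidal representation $\Pi$ of $\mathrm{Sp}_4(\mathbb A_F)$, holomorphic of weight two, and a non-zero map
$$
\mathcal S(\hat B^2)\otimes\pi\otimes\pi'\longrightarrow\Pi_{\mathrm{fin}}
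$$
that is $H(\hat F)$-invariant and $\mathrm{Sp}_4(\hat F)$-equivariant. At a finite place, $\Pi_v$ therefore occurs in the Weil representation for $B_v$. At a real place it is the lowest weight module of weight two, which occurs for the positive definite space of dimension four.

The unramified theta correspondence [Ral] computes the partial standard $L$-function:
$$
L^S(s,\Pi)=\zeta_F^S(s)\,L^S(s,\pi\times\pi').
$$
Rankin–Selberg $L$-functions do not vanish at $s=1$, so this has a pole there. By Kudla and Rallis [KR, Thm. 7.2.5], such a pole implies that $\Pi$ has a non-zero global theta lift for some four-dimensional quadratic space $W/F$ of trivial discriminant.

By the conservation relations [SZ], valid also at real places, a representation of $\mathrm{Sp}_4(F_v)$ cannot occur for two non-isometric four-dimensional spaces of the same discriminant. Hence $W$ is split at all finite places and positive definite at all $d$ real places. Since $d$ is odd, this contradicts Hilbert reciprocity. ∎

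### 2.5. Heegner points

Let $K/F$ be a CM extension in which every prime dividing $N$ splits. Embed $K$ in $B$, and let $w_0$ be a fixed point of $K^\times$. The points $[w_0,g]$ are defined over the maximal ring class extension $K^{\mathrm{rc}}$ of $K$, and $\iota$ acts on $\operatorname{Gal}(K^{\mathrm{rc}}/K)$ by inversion. We describe the constructions for $E$; those for $E'$ are the same and carry a prime.

Let $T_p$ be the Tate module of $E$, and $V=T_p\otimes\mathbb Q_p$. By Serre [Se] and Faltings, the Galois image on $T_p\oplus T_p'$ is open in the group of pairs with equal determinant. This has three consequences.

- (G1) Some element fixing $K^{\mathrm{rc}}$ acts on $T_p$ as a scalar $\nu\neq1$. (Take $\sigma\iota\sigma\iota$, with $\sigma$ a scalar of infinite order.)
- (G2) $K^{\mathrm{rc}}\cap K(E[p^\infty])$ is finite over $K$.
- (G3) The image in $\operatorname{Aut}T_p'$ of the group fixing $K^{\mathrm{rc}}(E[p^\infty])$ contains an open subgroup of $\mathrm{SL}_2(\mathbb Z_p)$.

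Fix a prime $\mathfrak p\mid p$ of $F$. Let $\Gamma_{\mathfrak p}$ be the maximal torsion-free quotient of the ring class group of conductor $\mathfrak p^\infty$. The root number of $E/K$ is $(-1)^d=-1$. By [CV, Thm. 1.5], for every large $n_0$ there is a character $\chi$ of $\Gamma_{\mathfrak p}$ of conductor $\mathfrak p^{n_0}$ with $L'(E/K,\chi,1)\ne0$. By (G2) we may choose $\chi$ so that $\chi(\sigma_1)^2\neq1$ for some $\sigma_1\in G_K$ acting trivially on $T_p$. Put $\mathcal O=\mathbb Z_p[\chi]$.

By the Gross–Zagier formula [YZZ2, Thm. 1.2], the $\chi$-component of $f[w_0,1]$ is non-zero for some $f\in\pi$. Since $\pi_{\mathfrak p}$ is spanned by translates of a spherical vector, we may instead take $f$ spherical at $\mathfrak p$ and translate the CM point at $\mathfrak p$. The translated point has conductor at least $\mathfrak p^{n_0}$ there. By the second relation below, we may assume that its conductor is exactly $\mathfrak p^{n_0}$.

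Choose a common level $U$ for $f$ and $f'$ that is maximal at $\mathfrak p$ and small enough to meet $K^\times/F^\times$ trivially. Let $S$ be a finite set of primes containing those that divide $N$, ramify in $K$, or occur in the level or in the conductor of $[w_0,1]$. Let $\mathfrak a=\mathfrak n\mathfrak p^j$, where $\mathfrak n$ is a squarefree product of inert primes outside $S$. Applying $f$ to the usual CM points of conductor $\mathfrak a$ relative to $[w_0,1]$ gives points $y(\mathfrak a)$ over fields $K(\mathfrak a)\subset K^{\mathrm{rc}}$.

For an inert prime $\ell\nmid\mathfrak a$ outside $S$, of norm $q$, the group $G_\ell=\operatorname{Gal}(K(\mathfrak a\ell)/K(\mathfrak a))$ is cyclic of order $q+1$. It is the inertia group at $\ell$; fix a generator $t$. After multiplying $f$ by an integer, we have the standard relations ([Ne, §4], [CV, §6]):
$$
\begin{aligned}
\operatorname{Tr}y(\mathfrak a\ell)&=a_\ell\,y(\mathfrak a),\\
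\operatorname{Tr}y(\mathfrak n\mathfrak p^{j+1})&=a_{\mathfrak p}\,y(\mathfrak n\mathfrak p^j)-y(\mathfrak n\mathfrak p^{j-1})\qquad(j\ge1),\\
y(\mathfrak a\ell)&\equiv\mathrm{Fr}_\ell\,y(\mathfrak a)\quad\text{modulo every prime above }\ell .
\end{aligned}
$$
Here $a_v=a_v(E)$ is the trace of Frobenius. Our choices ensure that
$$
\sum_\sigma\chi(\sigma)\,\sigma y(\mathfrak p^{n_0})\ \text{ is not torsion}.\tag{nv}
$$

### 2.6. Auxiliary primes and Selmer groups

Fix a non-principal ultrafilter on the indices $i\in\mathbb N$. Limits in $i$, and the words "almost all $i$", refer to it. An *ultraprime of type $E$* is a sequence $\mathfrak l=(\ell_i)$ of primes outside $S$, inert in $K$, such that in $\mathbb Z_p$
$$
\mathrm{Nm}\,\ell_i\to-1,\qquad a_{\ell_i}(E)\to0,\qquad\lim a_{\ell_i}(E')\neq0 .
$$
Type $E'$ is defined symmetrically. We often suppress the index $i$.

Let $\Sigma$ be a finite set of ultraprimes. The groups of classes in $H^1(K,T_p/p^k)$ unramified outside $S\cup\Sigma_i$ have order bounded in $i$. Let $H^1_\Sigma(T_p)$ be the inverse limit over $k$ of their ultraproducts, and let $H^1_\Sigma(V)=H^1_\Sigma(T_p)\otimes\mathbb Q_p$. Both limits are exact on these finite groups, so long exact sequences and Poitou–Tate duality carry over [Sw, §2].

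Let $\mathcal N$ be the ultrapower of the absolute Galois group of $K^{\mathrm{rc}}(E[p^\infty])$. A class in $H^1_\Sigma(V)$ restricts to a homomorphism $\mathcal N\to V$. A sequence $x=(x_i)$ in $E(K^{\mathrm{rc}})\otimes\mathcal O$ gives a Kummer homomorphism $\langle x,\cdot\rangle:\mathcal N\to T_p\otimes\mathcal O$. By (G1) and Sah's lemma:

- restriction to $\mathcal N$ is injective on $H^1_\Sigma(V)$;
- if $\langle x,\cdot\rangle=0$, then for each $k$ and almost all $i$, the element $(\nu-1)x_i$ is divisible by $p^k$ over any ring class field over which $x_i$ is defined;
- $\nu-1$ kills $E(K^{\mathrm{rc}})[p^\infty]$.

The local cohomology of $V$ vanishes at ultraprimes of type $E'$ and at primes of $S$ not above $p$. At an ultraprime $\mathfrak l$ of type $E$, let $\phi$ be the square of a Frobenius element of $F$. It acts trivially on $T_p$ and on every ring class character. The local $H^1$ is $V\oplus V$, by evaluation at $\phi$ and $t$. Each $\iota$-eigenspace is a hyperbolic plane for the Tate pairing. Its two isotropic lines consist of the unramified classes and of the classes vanishing at $\phi$.

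Let $\mathrm{Sel}_\Sigma\subset H^1_\Sigma(V)$ consist of the classes that lie in the local Kummer images above $p$ and vanish at $\phi$ for each $\mathfrak l\in\Sigma$ of type $E$. Ultraprimes of type $E'$ do not affect this space.

Suppose we relax the condition at a new $\mathfrak l$ of type $E$. By global duality, the image in each local eigenspace is one of the two isotropic lines. Hence
$$
\dim\mathrm{Sel}^\pm_{\Sigma\cup\{\mathfrak l\}}=
\begin{cases}
\dim\mathrm{Sel}^\pm_\Sigma-1&\text{if some }s\in\mathrm{Sel}_\Sigma^\pm\text{ has }s(\phi)\ne0,\\
\dim\mathrm{Sel}^\pm_\Sigma+1&\text{otherwise.}
\end{cases}\tag{step}
$$

Put $h=[K(1):K]$. Define $\eta_\ell:G_K\to\mathbb Z/(q+1)$ by $\sigma^h|_{K(\ell)}=t^{\eta_\ell(\sigma)}$. For a set $\Sigma$ of type $E$, with product $\mathfrak n$, lift the values of the $\eta_\ell$ to integers and put
$$
x_\Sigma=\sum_{\sigma\in\operatorname{Gal}(K(\mathfrak n\mathfrak p^{n_0})/K)}\chi(\sigma)\prod_{\ell\mid\mathfrak n}\eta_\ell(\sigma)\cdot\sigma y(\mathfrak n\mathfrak p^{n_0}),\qquad\kappa_\Sigma=\langle x_\Sigma,\cdot\rangle .
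$$
A sum of this form in which some factor $\eta_\ell$ is missing is divisible by $a_\ell$, which tends to $0$. It follows that
$$
\kappa_\Sigma(\sigma g\sigma^{-1})=\chi(\sigma)\,\sigma\kappa_\Sigma(g)\qquad(\sigma\in G_K,\ g\in\mathcal N).
$$
Call $\Sigma$ *good* if $\kappa_\Sigma\ne0$. The empty set is good by (nv).

**Lemma 2.6.1.** *Let $\Sigma$ be good. Let $s_0\in\mathrm{Sel}^+_\Sigma$ be zero or the Kummer class of a point of $E(F)$. Let $s^\pm\in\mathrm{Sel}_\Sigma^\pm$ lie outside $\mathbb Q_ps_0$; either may be omitted. Then there is a new $\mathfrak l$ of type $E$ such that $s_0(\phi)=0$, $s^\pm(\phi)\ne0$, and $\Sigma\cup\{\mathfrak l\}$ is good.*

*Proof.* For $g\in\mathcal N$ put $\phi_g=(\iota g)^2\in\mathcal N$. Let $\mathcal N_0$ be the kernel of $s_0$ on $\mathcal N$. A class $s$ of sign $\pm$ satisfies $s(\phi_g)=(1\pm\iota)s(g)$. We claim that the homomorphisms $g\mapsto s^\pm(\phi_g)$ and $g\mapsto\kappa_\Sigma(\phi_g)$ are non-zero on $\mathcal N_0$.

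If $s^\pm(\mathcal N_0)=0$, then $s^\pm|_{\mathcal N}$ factors equivariantly through $s_0$. As $V$ is absolutely irreducible, $s^\pm$ would be a multiple of $s_0$. So the Galois-stable group $s^\pm(\mathcal N_0)$ spans $V$, and it is not killed by $1\pm\iota$.

Next take $g\in\mathcal N$ with $\kappa_\Sigma(g)\ne0$. For $\sigma=\sigma_1^{\pm1}$, the commutator $[\sigma,g]$ lies in $\mathcal N_0$, and
$$
\kappa_\Sigma(\phi_{[\sigma,g]})=(\chi(\sigma)-1)\,\kappa_\Sigma(g)+(\chi(\sigma)^{-1}-1)\,\kappa_\Sigma(\iota g\iota).
$$
These two values cannot both vanish, since $\chi(\sigma_1)^2\ne1$. This proves the claim.

The targets of these homomorphisms are torsion-free, so one $g\in\mathcal N_0$ avoids all their kernels. Multiplying $g$ by an element of $[\mathcal N,\mathcal N]$ changes none of the values. By (G3) we may therefore also assume that $\iota g$ has non-zero trace on $T_p'$.

By Chebotarev's theorem, choose $\ell_i$ with Frobenius $\iota g_i$ in a large finite Galois extension of $F$. We take this extension to contain the $p^i$th division points of the points occurring in $x_{\Sigma,i}$, and all extensions of degree at most $i$ that are unramified outside $S\cup\Sigma_i$. Then $\mathfrak l=(\ell_i)$ has type $E$, the conditions on $s_0$ and $s^\pm$ hold, and $\kappa_\Sigma(\phi)\ne0$.

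It remains to prove that $\Sigma\cup\{\mathfrak l\}$ is good, which is Kolyvagin's computation. Write $x=x_\Sigma$. Lift the group ring element defining $x$, and apply it to $y(\mathfrak n\ell\mathfrak p^{n_0})$ to get $x_1$. Then $\operatorname{Tr}_{G_\ell}x_1=a_\ell x$, and $x_1\equiv\mathrm{Fr}\,x$ above $\ell$. Put $\partial=\sum_{j=0}^qjt^j$, so that $(t-1)\partial=q+1-\operatorname{Tr}_{G_\ell}$. For each $k$ and almost all $i$,
$$
x_{\Sigma\cup\{\mathfrak l\}}\equiv h\,\partial x_1\pmod{p^k}.
$$

Suppose $\kappa_{\Sigma\cup\{\mathfrak l\}}=0$. Then $(\nu-1)h\,\partial x_1=p^kR$ for some $R\in E(K(\mathfrak n\ell\mathfrak p^{n_0}))\otimes\mathcal O$. Apply $t-1$, divide by $p^k$, and multiply by $\nu-1$ to remove torsion. Now reduce modulo a prime above $\ell$, where $t$ acts trivially. Since $\mathrm{Fr}^2\bar x=\bar x$, we obtain
$$
\frac{a_\ell\,\mathrm{Fr}-(q+1)}{p^k}\,(\nu-1)^2h\,\bar x=0 .
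$$
The operator here is the isogeny $(\mathrm{Fr}^2-1)/p^k$, whose kernel is $p^kE(\mathbb F_{q^2})$. Thus $(\nu-1)^2h\,\kappa_\Sigma(\phi)\equiv0\pmod{p^k}$ for every $k$. This contradicts $\kappa_\Sigma(\phi)\neq0$. ∎

### 2.7. A common tower for $E$ and $E'$

Let $\Sigma_1$ be good for $E$ and $\Sigma_2$ good for $E'$. Put $\Sigma=\Sigma_1\cup\Sigma_2$, with product $\mathfrak n$. Let $\lambda$ be the unit root of Frobenius for $E$ at $\mathfrak p$. The points
$$
\lambda^{-j}\bigl(y(\mathfrak n\mathfrak p^j)-\lambda^{-1}y(\mathfrak n\mathfrak p^{j-1})\bigr),\qquad j\ge1,
$$
are compatible under traces. The projection to $\Gamma_{\mathfrak p}$ and the limits of the $\eta_\ell$ map the ultrapower of $G_K$ to $\Gamma=\Gamma_{\mathfrak p}\times\mathbb Z_p^\Sigma$. For each such point $z$, form $\sum_\sigma\langle\sigma z,\cdot\rangle[\sigma]$. In the limit these sums give a homomorphism
$$
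\theta:\mathcal N\to T_p\otimes\mathbb Z_p[[\Gamma]].
$$

We check that $\theta\ne0$. Map $\mathbb Z_p[[\Gamma]]$ to $\mathcal O[\epsilon_{\mathfrak l}:\mathfrak l\in\Sigma_1]/(\epsilon_{\mathfrak l}^2)$ by
$$
(\sigma,(n_{\mathfrak l}))\mapsto\chi(\sigma)\prod_{\mathfrak l\in\Sigma_1}(1+n_{\mathfrak l}\epsilon_{\mathfrak l}).
$$
The coefficient of $\prod\epsilon_{\mathfrak l}$ in the image of $\theta$ is
$$
\lambda^{-n_0}\prod_{\mathfrak l\in\Sigma_2}\bigl(\lim a_{\ell_i}(E)\bigr)\cdot\kappa_{\Sigma_1}\neq0 .
$$
In the same way $\theta'\ne0$.

Choose $\eta:\Gamma\to\mathbb Z_p$ that is non-zero on each factor of $\mathbb Z_p^\Sigma$ and under which $\theta$ and $\theta'$ remain non-zero. For this it suffices to avoid the zeros of the leading forms of finitely many non-zero power series. Rescale the resulting Galois character so that it is surjective. For each $n$ and almost all $i$, it cuts out a cyclic ring class extension $L_n=L_{n,i}$ of $K$ of degree $p^n$. Let $z_n\in E(L_n)\otimes\mathbb Z_p$ be the trace to $L_n$ of the points above.

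Let $\Lambda=\mathbb Z_p[[\gamma-1]]$ be the Iwasawa algebra of this tower. Define $H^1_\Sigma(T_p\otimes\Lambda)$ as before, from the cohomology of $T_p/p^k$ over $L_n$, taking the inverse limit over both $k$ and $n$. The Kummer classes $\delta z_n$ define an element $\theta_\eta$ of this module, and its restriction to $\mathcal N$ is non-zero.

**Proposition 2.7.1.** *There are integers $a,c\ge0$ and a class $\mathbf y\in H^1_\Sigma(T_p\otimes\Lambda)$ with*
$$
p^c\theta_\eta=(\gamma-1)^a\,\mathbf y,
$$
*whose image $u$ in $H^1_\Sigma(V)$ is a non-zero element of $\mathrm{Sel}_{\Sigma_1}$. The same holds for $E'$ and $\Sigma_2$, in the same tower.*

*Proof.* The kernel of $H^1_\Sigma(T_p\otimes\Lambda)\to H^1_\Sigma(T_p)$ consists of the multiples of $\gamma-1$. So whenever a class has torsion image, we can multiply it by a power of $p$ and divide by $\gamma-1$. Starting from $\theta_\eta$, this process stops, because a non-zero element of $T_p\otimes\Lambda$ is divisible by only finitely many powers of $\gamma-1$. This gives $\mathbf y$ with $u\ne0$.

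Let $\mathfrak l\in\Sigma_1$. In the limit $\phi$ and $t$ commute, since $q^2\to1$. The element $\phi$ acts trivially on $T_p\otimes\Lambda$, and $t$ acts by a non-trivial power of $\gamma$. The cocycle relation gives $(t-1)\mathbf y(\phi)=0$. Hence $\mathbf y(\phi)=0$, and so $u(\phi)=0$.

Let $v\mid p$. Since $E$ is ordinary, the universal norms from any $\mathbb Z_p$-extension of $K_v$ have finite index in $E(K_v)\otimes\mathbb Z_p$ [Ma]. Let $\mathbf r=(r_n)$ be a norm-compatible family of points over the algebras $L_n\otimes_KK_v$. Its $\Lambda$-valued Tate pairing with $\theta_\eta$ is zero, because both consist of Kummer classes. As $\Lambda$ is a domain, its pairing with $\mathbf y$ is zero too. So $u$ is orthogonal to $r_0$. The points $r_0$ span the local Kummer image, which is its own annihilator. Therefore $u$ lies in it. ∎

Taking $\Sigma_2$ empty, we see in particular that $\mathrm{Sel}_{\Sigma_1}\ne0$ for every good $\Sigma_1$.

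**Corollary 2.7.2.** *For every non-torsion $P\in E(F)$ there is a good $\Sigma_1$ with $\mathrm{Sel}_{\Sigma_1}=\mathbb Q_p\,\delta P$.*

*Proof.* Start from the empty set and apply Lemma 2.6.1 repeatedly with $s_0=\delta P$. The class $\delta P$ remains in the Selmer group. Consider the pair $(\dim\mathrm{Sel}^+-1,\ \dim\mathrm{Sel}^-)$. By (step), if both entries are positive we can lower both by one. If only one is positive, we can lower it by one while the other becomes $1$. So we reach $(0,0)$, $(1,0)$ or $(0,1)$.

In the last two cases the eigenspaces have dimensions $(2,0)$ or $(1,1)$. Continuing with $s_0=0$, we would pass through $(1,1)$ to a good set with zero Selmer group. This is impossible, so we are in the first case. ∎

### 2.8. The end of the proof

Let $P\in E(F)$ and $Q\in E'(F)$. We show that $\beta(P,Q)=0$, and may assume that neither point is torsion. Choose $\Sigma_1$ for $P$ and $\Sigma_2$ for $Q$ by Corollary 2.7.2, and apply Proposition 2.7.1. After multiplying by powers of $p$, the images of $\mathbf y$ and $\mathbf y'$ in $H^1_\Sigma(T_p)$ and $H^1_\Sigma(T_p')$ are $b\,\delta P$ and $b'\delta Q$, for some non-zero $b,b'\in\mathbb Z_p$.

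Fix $n$, and let $\mathrm N$ be the norm element of the group $\Delta=\langle\gamma\rangle/\langle\gamma^{p^n}\rangle$. In $\mathbb Q_p[\Delta]$ we can write
$$
1=p^{-n}\mathrm N+\rho\,(\gamma-1)^a,
$$
where $\rho$ has augmentation zero. Choose $k\ge n$ such that $p^k\rho$ is integral. For almost all $i$, the component $\mathbf y_n\in H^1(L_n,E[p^k])$ of $\mathbf y$ satisfies
$$
0=p^k\mathbf y_n=\delta\bigl(p^{k-n}bP+p^{k+c}\rho z_n\bigr).
$$
The point in parentheses is thus divisible by $p^k$ in $E(L_n)\otimes\mathbb Z_p$. The same argument applies to $E'$. So there is an index $i$ for which
$$
R=p^{-n}bP+p^c\rho z_n\qquad\text{and}\qquad R'=p^{-n}b'Q+p^{c'}\rho'z_n'
$$
lie in the images of $E(L_n)\otimes\mathbb Z_p$ and $E'(L_n)\otimes\mathbb Z_p$ respectively.

The conjugates of $z_n$ and $z_n'$ are combinations of points $f[w_0,g]$ and $f'[w_0,g']$. These are the values at $[w_0,1]$ of translates of $f$ and $f'$, so $\beta(\rho z_n,\rho'z_n')=0$ by Proposition 2.4.1. Also $\beta(P,\rho'z_n')=\beta(\rho z_n,Q)=0$, because $\beta$ is Galois-invariant and $\rho,\rho'$ have augmentation zero. Now (int) gives
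$$
[L_n:\mathbb Q]\,\beta(R,R')=2d\,p^{-n}\,bb'\,\beta(P,Q)\in\mathbb Z_p .
$$
The numbers $d,b,b'$ do not depend on $n$. Hence $\beta(P,Q)=0$, and Lemma 2.1.1 gives $\alpha=0$. Theorem B is proved. ∎

*Remark 2.8.1.* The hypotheses enter at the following points.

- (i) Ordinary reduction is used only in §2.7. It makes the points of $\mathfrak p$-power conductor trace-compatible, which carries the theorem of Cornut and Vatsal into the tower. It also supplies the local universal norms.
- (ii) The absence of isogenies is used in Lemma 2.2.1 to remove vertical cycles. Together with the absence of complex multiplication it gives (G3), which lets us adjust the two Selmer groups independently.
- (iii) The oddness of $[F:\mathbb Q]$ provides a Shimura curve common to $E$ and $E'$. It also gives the root number $-1$ and the contradiction in Proposition 2.4.1.
- (iv) The method cannot detect $p$-divisible subgroups of $T(X)$.

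## 3. The deduction of Theorems A and A′

Put $C_0=C/C_{\mathrm{tors}}$. If $C_0/p\ne0$, then the $p$-adic completion of $C_0$ is the completion of a non-zero free $\mathbb Z_p$-module. This gives a non-zero homomorphism $C\to\mathbb Z_p$, contrary to Theorem B. So $C_0$ is $p$-divisible and torsion-free, and
$$
C/p^n=C[p^\infty]/p^n .
$$

The scheme $\mathcal X$ is smooth over $\mathbb Z[1/N]$, and $p\mid N$. As a consequence of the Merkurjev–Suslin theorem, $CH^2(\mathcal X)[p]$ is a subquotient of the finite group $H^3_{\text{ét}}(\mathcal X,\mu_p^{\otimes2})$ [CR, §1]. Hence $C[p^\infty]$ is the direct sum of a divisible group and a finite group. The groups $C/p^n$ therefore have bounded order, and so do their quotients $T(X)/p^n$. The rest of Theorem A follows from the Mordell–Weil theorem and the decomposition
$$
CH_0(X)=\mathbb Z\oplus E(\mathbb Q)\oplus E'(\mathbb Q)\oplus T(X).
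$$

For Theorem A′, let $\widetilde X$ be the blow-up of $X$ along its $2$-torsion. Then $CH_0(\widetilde X)=CH_0(X)$, and $\widetilde X\to Y$ is a finite double cover. After inverting $2$, pull-back identifies $A_0(Y)$ with a direct summand of the degree zero classes on $X$ that are fixed by $-1$. Since $-1$ acts by negation on the Albanese variety, these classes lie in $T(X)[1/2]$. For odd $p$, the group $A_0(Y)/p^n$ is thus a direct summand of $T(X)/p^n$, and Theorem A applies. ∎
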